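\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\title[Decay estimates with rough magnetic fields]{Decay estimates for Schr\"{o}dinger's equation with rough magnetic fields in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\Z}{\mathcal Z}
\newcommand{\W}{\mathcal W}
\newcommand{\U}{\mathcal U}
\newcommand{\NN}{\mathcal N}
\newcommand{\les}{\lesssim}
\newcommand{\dd}{\,d}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\lb}{\label}
\newcommand{\ov}{\overline}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
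\DeclareMathOperator{\re}{Re}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}

\begin{document}
\begin{abstract}
We prove the $L^1\to L^\infty$ decay estimate for the Hamiltonian $H=(-i\nabla-A)^2+V$ on $\R^3$ under a gauge-invariant, scaling-critical condition on the size of the field $B=\curl A$: integrability against the inverse distance to a line, uniformly over all lines. The electric potential is of Kato type. Both $B$ and $V$ may be large, and neither needs any derivatives. For large data we assume that $H$ has no eigenvalue in $[0,\infty)$ and no resonance at zero.

We also show that this size condition is the weakest one that gives a uniform estimate, and that decay can fail for a small, compactly supported potential $A$ which is in $H^1$ and in every $C^\alpha$, $\alpha<1$.
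\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
\subsection{Setup}

Given $A:\R^3\to\R^3$ and $V:\R^3\to\R$, let $D=\nabla-iA$, $H_A=-D\cdot D$, and
$$
H=H_A+V=-\Delta+i(A\nabla+\nabla A)+|A|^2+V.
$$
We measure $V$ in the global Kato norm of \cite{RodSch}. For the magnetic field $B=\curl A$ we use the analogous norm with lines in place of points:
$$
\|V\|_\K=\sup_{y\in\R^3}\int_{\R^3}\frac{|V(x)|\dd x}{|x-y|},\qquad
\|B\|_\LL=\sup_{\text{lines }\ell}\int_{\R^3}\frac{|B(x)|\dd x}{\dist(x,\ell)}.
$$
Both norms are invariant under the scaling of the equation, and $\|f\|_\K\le\|f\|_\LL$. Let $\K_0$ and $\LL_0$ be the closures of $C_c^\infty$ in $\K$ and $\LL$. Recall that $L^{3/2,1}\subset\K_0$. Integration by parts in cylindrical coordinates (see \cite[Section 2.5]{BecKwo}) and H\"older's inequality give
\be\lb{embed}
\|f\|_\LL\le\|\nabla f\|_{L^1}\ \text{ for } f\in\dot W^{1,1},\qquad
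\|f\one_{|x|\le L}\|_\LL\les_p L^{2-3/p}\|f\|_{L^p}\ \text{ for }p>2.
\ee
Thus $\LL_0$ contains $\dot W^{1,1}$, the compactly supported $L^p$ functions for $p>2$, and all functions bounded by $C\langle x\rangle^{-2-\epsilon}$.

A change of gauge conjugates $H$ by a function of modulus one and has no effect on our statements. So, unless otherwise indicated, we associate to a divergence-free $B\in\LL$ the Coulomb potential
\be\lb{coulomb}
A=\frac1{4\pi}\curl(|x|^{-1}*B).
\ee
Then $|A|^2\in\K$ by Lemma \ref{potentials}. We have the standard bound $4\pi\int|V||f|^2\le\|V\|_\K\|\nabla f\|_{L^2}^2$ and the diamagnetic inequality $|\nabla|f||\le|Df|$. Hence $H$ is self-adjoint with form domain $H^1$, provided that $V\in\K_0$ or $\|V\|_\K<4\pi$.

\subsection{Main results}

Let $P_{ac}$ be the projection on the absolutely continuous subspace of $H$.

\begin{theorem}\lb{main}
Let $B\in\LL_0$ and $V\in\K_0$, and suppose that $H$ has no eigenvalue in $[0,\infty)$ and no resonance at $0$. Then
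\be\lb{decay}
\|e^{itH}P_{ac}f\|_{L^\infty}\les|t|^{-3/2}\|f\|_{L^1}.
\ee
Moreover, if $B\in\LL$ and $V\in\K$ have norms below a certain absolute constant, then $P_{ac}=I$ and \eqref{decay} holds with an absolute constant, without spectral assumptions.
\end{theorem}

In the following cases only zero energy has to be checked.

\begin{corollary}\lb{cor}
Let $V\in L^{3/2,1}$ and assume one of the following:
\begin{enumerate}
\item[(i)] $|B(x)|\les\langle x\rangle^{-2-\epsilon}$ for some $\epsilon>0$;
\item[(ii)] $B$ has compact support and is in $L^p$ for some $p>2$;
\item[(iii)] in some gauge, $A\in L^2$ and $\nabla^2A\in L^1$.
\end{enumerate}
If $H$ has no eigenvalue or resonance at $0$, in particular if $V\ge0$, then \eqref{decay} holds.
\end{corollary}

The closest earlier result is the theorem of Beceanu and Kwon \cite{BecKwo}. It requires four derivatives of $A$, two derivatives of the scalar potential, logarithmically strengthened Kato conditions, and roughly $|x|^{-2}$ decay of $A$. Writing $H=-\Delta+U$, it also requires $0$ to be regular for $-\Delta-U$, and the authors ask whether this is necessary.

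Their hypotheses imply that $A\in L^2$, $\nabla^2A\in L^1$, and that $|A|^2$, $\Div A$, and the scalar potential are in $L^{3/2,1}$. So case (iii), together with the small data statement, already contains their theorem and removes the condition on $-\Delta-U$. Case (i) allows discontinuous fields and potentials $A$ that decay like $|x|^{-1-\epsilon}$.

Our second theorem shows that the space $\LL$ is dictated by the problem.

\begin{theorem}\lb{sharp}
(a) Let $m:\R^3\to[0,\infty]$ be lower semicontinuous. Then $m\in\LL$ if and only if there are $\epsilon,C>0$ such that $\|e^{itH_A}\|_{L^1\to L^\infty}\le C|t|^{-3/2}$ for all $t\ne0$ and all real $A\in C_c^\infty$ with $|\curl A|\le\epsilon m$.

(b) There is a real $A\in H^1\cap\bigcap_{\alpha<1}C^\alpha$, supported in the unit ball and arbitrarily small in $H^1\cap L^\infty$, such that \eqref{decay} fails for $H=H_A$, although $P_{ac}=I$ and there is no resonance at $0$.
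\end{theorem}

In particular, the range $p>2$ in Corollary \ref{cor} is optimal. Also, $\LL_0$ cannot be replaced in Theorem \ref{main} by $\K_0$ or $L^{3/2,1}$, although these have the same scaling.

\subsection{The spectrum}\lb{spectrum}

The precise spectral hypothesis in Theorem \ref{main} is the following.

\begin{assumption}\lb{a1}
The equation $H\psi=0$ has no nonzero solution with $\psi\in L^{3,\infty}$ and $D\psi\in L^2$, and $H$ has no positive eigenvalue.
\end{assumption}

Nothing is assumed about positive resonances, because Lemma \ref{fredholm} shows that they would be eigenvalues. The first condition is automatic if $V\ge0$ or $\|V\|_\K<4\pi$. Indeed, such a $\psi$ is in $\dot H^1$, and pairing the equation with $\psi$ gives $D\psi=0$, so that $|\psi|$ is constant.

For the second condition we use this special case of the theorem of Koch and Tataru on gradient potentials \cite{KocTat}: \emph{if $V\in L^{3/2}$, and $A$ is either in $L^2\cap L^3$ or bounded by $C\langle x\rangle^{-1-\epsilon}$, then $H$ has no positive eigenvalue.} We do not prove that positive eigenvalues are absent for all large $B\in\LL_0$ and $V\in\K_0$. In that generality their absence remains a hypothesis, as it is in the scalar theorem of \cite{BecGol}.

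A potential $V\in\K_0$ is form-compact relative to $H_A\ge0$. So the negative spectrum is discrete, and it plays no role below.

\subsection{History of the problem}

For $A=0$, estimate \eqref{decay} goes back to Journ\'e, Soffer, and Sogge \cite{JoSoSo}. Rodnianski and Schlag \cite{RodSch} treated small Kato potentials. Beceanu and Goldberg \cite{BecGol} treated $V\in\K_0$, using an operator-valued Wiener theorem that originates in \cite{Bec}. Their result is the case $B=0$ of Theorem \ref{main}.

With a magnetic potential, Strichartz estimates were obtained in \cite{ErGoSc} and \cite{DFVV}, weighted $L^2$ decay in \cite{KomKop}, and high frequency dispersive bounds with losses in \cite{CaCuVo}. Estimates from $L^1$ to $L^\infty$ for certain homogeneous potentials are proved in \cite{FFFP}. To our knowledge, \cite{BecKwo} is the only previous work that proves \eqref{decay} for a general class of magnetic potentials on $\R^3$. It also contains bounds for the wave propagator, which we do not pursue here.

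The difficulty is that every factor $A\nabla$ in the Born series costs a power of the frequency. In \cite{BecKwo} this loss is recovered by differentiating integrals over ellipsoids, and the weight $1/\dist(x,\ell)$ already appears in those computations. Here we do not expand in $A$. At frequency $N$, the part of $A$ that is smooth at scale $1/N$ is handled by an exact quadratic identity for its resolvent, Lemma \ref{identity}, whose coefficient is the magnetic field. The rest of $A$ behaves like a Kato potential and is treated together with $V$, by the method of \cite{BecGol}.

Three other ingredients have known sources. Lemma \ref{identity} is a resolvent version of Klainerman's formula \cite{Kla} expressing $(t^2-|x|^2)\partial_t$ through dilations and Lorentz boosts. The approximation of the resolvent by $e^{i\phi}G_0$ comes from gauge-invariant perturbation theory, see \cite{Nen}. The examples in Theorem \ref{sharp} adapt the potentials oscillating along confocal ellipsoids of Goldberg and Visan \cite{GolVis}.

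\section{Preliminaries}
\subsection{Definitions and notations}

Repeated indices are summed, and operators are identified with their kernels. The constants implicit in $\les$ may depend on an upper bound for $\|B\|_\LL+\|V\|_\K$. In statements about large data they may depend on $B$ and $V$ themselves. Let
$$
\|a\|_{\K_2}=\sup_y\int\frac{|a(x)|\dd x}{|x-y|^2},\qquad \|a\|_\Z=\|a\|_{\K_2}+\||a|^2\|_\K^{1/2},
$$
and let $\Z_0$ be the closure of $C_c^\infty$ in $\Z$.

Fix a radial $\varphi\in C_c^\infty$, $\varphi\ge0$, of integral one and supported in the unit ball. For $N\in2^{\mathbb Z}$ let $\varphi_N=N^3\varphi(N\cdot)$ and
$$
A_N=\varphi_N*A,\qquad B_N=\varphi_N*B,\qquad a_N=A-A_N,\qquad
\epsilon_N=N\sup_\ell\int_{\dist(x,\ell)\le1/N}|B(x)|\dd x.
$$

The spectral parameter is $-\kappa^2$, where $\kappa=s+i\lambda$ and $s>0$. We write $r=|x-y|$ and $\omega=(x-y)/r$. For a kernel $P(\kappa;x,y)$ let
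$$
\tau P=-\partial_\kappa P,\qquad \delta_kP=x_kP-Px_k=(x_k-y_k)P,\qquad [P]=4\pi e^{\kappa r}P.
$$
Thus $[\tau P]=(r-\partial_\kappa)[P]$. The derivative $D$ acts on the first spatial variable of a kernel.

\subsection{The free and magnetic resolvents}

In this subsection $A\in C_c^\infty$ is real, in any gauge. Let
$$
G=(H_A+\kappa^2)^{-1},\qquad G_0=\frac{e^{-\kappa r}}{4\pi r},\qquad F_{jk}=\partial_jA_k-\partial_kA_j.
$$
The operator $G$ preserves the Schwartz class. Its kernel is smooth off the diagonal, and locally it is $O(r^{-1})$, with first derivatives $O(r^{-2})$. Since $[D_j,D_k]=-iF_{jk}$,
$$
\Phi_k:=[H_A,D_k]=i(D_jF_{jk}+F_{jk}D_j).
$$

\begin{lemma}\lb{identity}
$\kappa(\tau^2-r^2)G=(\tau G)\Phi_k(\delta_kG)-(\delta_kG)\Phi_k(\tau G)$.
\end{lemma}
\begin{proof}
Both $\tau$ and $\delta_k$ are derivations, with $\tau G=2\kappa G^2$, $\delta_kG=-2GD_kG$, and $\delta_kD_k=-3$. Hence
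$$
\tau^2G=8\kappa^2G^3-2G^2,\qquad r^2G=\delta_k\delta_kG=8GD_kGD_kG+6G^2.
$$
So $(\tau^2-r^2)G=8GXG$, where $X=\kappa^2G-I-D_kGD_k$. Now $\kappa^2G-I=D_kD_kG=GD_kD_k$ and $[D_k,G]=G\Phi_kG$, which give
$$
X=D_kG\Phi_kG=-G\Phi_kGD_k.
$$
Therefore $8\kappa GXG=-2(\delta_kG)\Phi_k(\tau G)=2(\tau G)\Phi_k(\delta_kG)$. Take the average.
\end{proof}

Let $\phi(x,y)=\int_0^1A(y+\theta(x-y))\cdot(x-y)\dd\theta$ and $\alpha(x,y)=A(x)-\nabla_x\phi(x,y)$. Then
\be\lb{alpha}
\alpha_j(x,y)=\int_0^1\theta F_{kj}(y+\theta(x-y))(x_k-y_k)\dd\theta,
\ee
so $\alpha\cdot\omega=0$. With $\Psi=i\Div_x\alpha+|\alpha|^2$ we have $e^{-i\phi}H_Ae^{i\phi}=-\Delta+2i\alpha\cdot\nabla+\Psi$. The first order term annihilates $G_0$, so
\be\lb{parametrix}
(H_A+\kappa^2)(e^{i\phi}G_0)=I+S,\qquad S=\Psi e^{i\phi}G_0.
\ee

The next lemma is only qualitative: its constants depend on $A$ and $K$.

\begin{lemma}\lb{apriori}
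Let $E=G-e^{i\phi}G_0$ and let $K$ be a ball. Uniformly for $x\ne y$ in $K$, the holomorphic function $\kappa\mapsto[E]$ is locally bounded on $\re\kappa>0$ and is $O(1/s)$ as $s=\re\kappa\to\infty$.
\end{lemma}
\begin{proof}
By \eqref{alpha}, $|\Psi|\le C_1$ on $\R^6$. For $s^2>C_1$ we may invert $I+S$ by a Neumann series. With $s'=(s^2-C_1)^{1/2}$, this gives
$$
|E|\le\sum_{j\ge1}C_1^jG_0(s)^{j+1}=G_0(s')-G_0(s)\le(s-s')e^{-s'r}.
$$
This is the second claim. Next, fix a large real $s_1$, so that the rows and columns of $G(s_1)$ are bounded in $L^2$. With $c=s_1^2-\kappa^2$, the operator $G(\kappa)-G(s_1)=c\,G(s_1)(I+c\,G(\kappa))G(s_1)$ has a bounded kernel, locally uniformly in $\kappa$. The same is true for $G_0$, and the first claim follows.
\end{proof}

\subsection{Algebraic structures}

For a compact set $I\subset\R$, let $\W(I)$ be the Wiener algebra on $I$, with norm
$$
\|f\|_{\W(I)}=\inf\Big\{\|\mu\|\ \Big|\ \mu\text{ is a finite measure and }f(\lambda)=\int_\R e^{-i\lambda\rho}\dd\mu(\rho)\text{ on }I\Big\}.
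$$
It is a Banach algebra, and $\|f\|_{L^\infty}\le\|f\|_{\W(I)}\les\|f\|_{L^\infty}+|I|\|f'\|_{L^\infty}$ when $I$ is an interval. Given $N$, let $I_N=\{N\le|\lambda|\le2N\}$. For a function of $\kappa$ we put
$$
\|f\|_s=\|f(s+i\,\cdot)\|_{\W(I_N)}.
$$
Then $\|e^{c\kappa}f\|_s=e^{cs}\|f\|_s$ for real $c$, and $\|\kappa^{\pm1}\|_s\les(s+N)^{\pm1}$. The function $f^*(\kappa)=\ov{f(\ov\kappa)}$ has the same norm as $f$.

\begin{definition}
For fixed $N$ and $s$, $\U$ is the Banach algebra of kernels with
$$
\|T\|_\U=\operatorname*{ess\,sup}_y\int_{\R^3}\|T(x,y)\|_s\dd x<\infty,
$$
under composition, with the identity adjoined.
\end{definition}

We regard the identity as a Dirac mass at $x=y$. On kernels independent of $\kappa$, the norm of $\U$ is the operator norm on $L^1$.

We also need a norm in the variable $s$. For an interval $J\subset(0,\infty)$ let
$$
\NN_J(h)=\int_J|h(s)|\dd s+\Big(\int_Js|h(s)|^2\dd s\Big)^{1/2}.
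$$
If $f$ is a function of $\kappa$, then $\NN_J(f)$ refers to $h(s)=\|f\|_s$.

\subsection{Broken rays}

Given $x$, $y$, and a third point $z$, let
$$
r_1=|z-y|,\quad r_2=|x-z|,\quad\omega_1=\frac{z-y}{r_1},\quad\omega_2=\frac{x-z}{r_2},\quad\rho=r_1+r_2,\quad\sigma=\rho-r,\quad r_*=\min(r_1,r_2).
$$
Let $d$ be the distance from $z$ to the segment $[x,y]$. We have $\nabla_z\sigma=\omega_1-\omega_2$, and $|\omega_1-\omega_2|^2=\sigma(\rho+r)/(r_1r_2)$ by the law of cosines. The point $(r_1x+r_2y)/\rho$ of the segment is at distance $r_1r_2|\omega_1-\omega_2|/\rho$ from $z$. Consequently
\be\lb{geometry}
d\le r_*,\qquad \frac d{r_*}\le|\omega_1-\omega_2|\le2\Big(\frac\sigma{r_*}\Big)^{1/2},\qquad d^2\le4\sigma r_*.
\ee

\subsection{Auxiliary results}

\begin{lemma}\lb{potentials}
Let $B\in\LL$ be a vector field and let $A$ be given by \eqref{coulomb}.

(a) $\|A\|_\Z\les\|B\|_\K$ and $\sup_\ell\int_\ell|A|\les\|B\|_\LL$.

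(b) $|a_N|\les|B|*(|x|^{-2}\one_{|x|\le1/N})$ and $\|B_N\|_\LL+N\|a_N\|_\LL+\|a_N\|_\Z+\epsilon_N\les\|B\|_\LL$. For every line $\ell$,
\be\lb{epsN}
N^{-2}\|B_N\|_{L^\infty}+N^{-1}\int_\ell|B_N|+N^{-2}\int_\ell|\nabla B_N|\les\epsilon_N.
\ee

(c) If $B\in\LL_0$, then $A\in\Z_0$, $a_N\in\Z_0\cap\K_0$, and
$$
\lim_{N\to\infty}\big(\epsilon_N+N\|a_N\|_\K+\|a_N\|_\Z+\|B-B_N\|_\LL\big)=0,\qquad
\lim_{N\to0}\big(\epsilon_N+N\|a_N\|_\K+\|B_N\|_\LL\big)=0.
$$
These limits are uniform on compact subsets of $\LL_0$.

(d) Suppose $\Div B=0$. Let $A^{(n)}=\chi(\cdot/n)A$, where $\chi\in C_c^\infty$ is real and equal to one near $0$, and let $B^{(n)}=\curl A^{(n)}$. Then $\|B^{(n)}\|_\LL\les\|B\|_\LL$. If $B\in\LL_0$, then $B^{(n)}\to B$ in $\LL_0$.
\end{lemma}
\begin{proof}
(a) We have $|A|\les|B|*|x|^{-2}$. The $\K_2$ bound and the line bound follow from $|x|^{-2}*|x|^{-2}=c|x|^{-1}$ and $\int_\ell|x-z|^{-2}=\pi/\dist(z,\ell)$. For the bound on $|A|^2$ it suffices to show that
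$$
\int\frac{dx}{|x-y||x-z|^2|x-z'|^2}\les\frac1{|z-z'|}\Big(\frac1{|z-y|}+\frac1{|z'-y|}\Big).
$$
Where $|x-z|\le|x-z'|$, the integrand is at most $Ch(x)/|x-y|$, with $h=|x-z|^{-2}(|x-z|+|z-z'|)^{-2}$. This function is radial about $z$ and has integral $4\pi/|z-z'|$, so Newton's theorem gives the bound. The other region is symmetric.

(b) By Newton's theorem, $k_N=|x|^{-1}-\varphi_N*|x|^{-1}$ is supported in $|x|\le1/N$, and $|\nabla k_N|\le|x|^{-2}$. Since $4\pi a_N=\curl(k_N*B)$, this is the pointwise bound. The norm bounds follow from translation invariance, part (a), and the definition of $\epsilon_N$. For \eqref{epsN}, integrate $\varphi_N$ and $|\nabla\varphi_N|$ along $\ell$ first.

(c) All the quantities are seminorms of $B$ bounded by $C\|B\|_\LL$, so we may take $B\in C_c^\infty$. Then $A$ is smooth and $O(\langle x\rangle^{-2})$, and $a_N\in C_c^\infty$. As $N\to\infty$, $\epsilon_N=O(N^{-1})$, while $a_N$ and $B-B_N$ are $O(N^{-2})$ and supported in a fixed ball. As $N\to0$, all three quantities are $O(N|\log N|)$.

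(d) We have $B^{(n)}=\chi(\cdot/n)B+n^{-1}(\nabla\chi)(\cdot/n)\times A$. Split $A=a_N+A_N$ with $N\approx1/n$. Part (b), the bound $|A_N|\les N\|B\|_\K$, and \eqref{embed} show that the second term has norm $\les\|B\|_\LL$. When $B$ is any test field, this term is a test field of norm $O(1/n)$. The conclusion follows by density.
\end{proof}

\begin{lemma}\lb{oscillation}
Fix a ball $K$, $\delta>0$, and a compact set $\mc C\subset\LL_0$ of real divergence-free fields. Let $\phi$ be the phase associated to $A_N$, where $\curl A\in\mc C$. There is $c>0$ such that, as $N\to\infty$,
$$
\Big\|\int e^{-\kappa\sigma+i\phi(x,z)+i\phi(z,y)}h(z)\dd z\Big\|_s\le o(1)\,e^{-cs}\|h\|_{C^1},
$$
uniformly over $\mc C$, $s>0$, $x\in K$, $y\in\R^3$, and $h$ supported in $K\cap\{d\ge\delta\}$.
\end{lemma}
\begin{proof}
On the support of $h$, $r_*$ is bounded. So \eqref{geometry} gives $\sigma\ge c$ and $|\nabla\sigma|\ge c$, while $|\nabla^2\sigma|\les1/\delta$. A change of gauge multiplies the integral by a constant of modulus one, so we may use \eqref{coulomb}.

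Given $\epsilon>0$, there are finitely many real test fields $B'$ such that, for large $N$, each $B_N$ is within $\epsilon$ of one of them in $\LL$. Let $A'$ and $\phi'$ be obtained from $B'$ through \eqref{coulomb}. By Lemma \ref{potentials}(a), replacing $\phi$ by $\phi'$ costs $C\epsilon e^{-cs}\|h\|_{L^\infty}$. The gradient of $\phi'$ is bounded by $C(\|A'\|_{L^\infty}+\sup_\ell\int_\ell|\nabla A'|)<\infty$. One integration by parts in the direction of $\nabla\sigma$ now gains the factor $\|\kappa^{-1}\|_s\les1/N$.
\end{proof}

\section{Proof of main results}
\subsection{Linear and bilinear estimates}

Until Proposition \ref{smooth}, $A\in L^2$ is real and compactly supported, and $B=\curl A\in\LL$. We fix $N$, and the symbols $D$, $G$, $E$, $\phi$, $F_{jk}$ refer to $A_N\in C_c^\infty$. The unknowns are
$$
W=[(\tau^2-r^2)G],\qquad u=(g_0,g_1,p_0,p_1)=\big(r[G],\ [\tau G],\ \kappa^{-1}r[DG],\ \kappa^{-1}[\tau DG]\big).
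$$
We compare $u$ with its free value, multiplied by the phase:
$$
u^0=e^{i\phi}\Big(1,\ 1,\ -\Big(1+\frac1{\kappa r}\Big)\omega,\ -\omega\Big).
$$

\begin{definition}
Let $\nu=s+N$. For any such quadruple $u$, its size $|u(x,y)|_s$ is the least $M$ such that, for $j=0,1$,
$$
\|g_j\|_s\le M,\quad\|g_0-g_1\|_s\le\frac M{\sqrt{sr}},\quad
\|p_j\|_s\le M\Big(1+\frac1{\nu r}\Big),\quad\|p_0-p_1\|_s\le M\Big(\frac1{\sqrt{sr}}+\frac1{\nu r}\Big).
$$
\end{definition}

Note that $|u^0|_s\les1$.

We now write Lemma \ref{identity} in terms of kernels. Since $G(\kappa)$ is the adjoint of $G(\ov\kappa)$, we have $G(x,z)=G(z,x)^*$ and $(GD_j)(x,z)=-(D_jG)(z,x)^*$. The terms in which $D_j$ falls on the factor produced by $\delta_k$ vanish, because $F_{jj}=0$. Thus $W=Q(u,u)$, where
\be\lb{Q}
Q(\tilde u,u)(x,y)=\frac i{4\pi}\int e^{-\kappa\sigma}F_{jk}(z)\Big\{\big(\omega_{1,k}\,\tilde g_1^*p_{0,j}-\omega_{2,k}\,\tilde g_0^*p_{1,j}\big)-\big(\omega_{1,k}\,\tilde p_{1,j}^*g_0-\omega_{2,k}\,\tilde p_{0,j}^*g_1\big)\Big\}\dd z.
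\ee
Here $\tilde u$ is evaluated at $(z,x)$ and $u$ at $(z,y)$. By the antisymmetry of $F$,
\be\lb{W0}
W^0:=Q(u^0,u^0)=\frac i{2\pi}\int e^{-\kappa\sigma+i\phi(x,z)+i\phi(z,y)}B_N(z)\cdot(\omega_1\times\omega_2)\dd z.
\ee

\begin{proposition}\lb{bilinear}
Let $k_s(z)=e^{-s\sigma/2}(sr_*)^{-1/2}\big(1+(Nr_*)^{-1/2}\big)$. Then
\be\lb{bil}
\|Q(\tilde u,u)(x,y)\|_s\les\int|B_N(z)|\,k_s(z)\,|\tilde u(z,x)|_s\,|u(z,y)|_s\dd z.
\ee
The same holds with $k_s$ replaced by $e^{-s\sigma}(1+(Nr_*)^{-1})$. If $J$ has left endpoint $\eta\ge0$ and $k_J=\NN_J(k_s)$, then for every measurable set $O$
\be\lb{kJ}
\int_O|B_N|k_J\dd z\les\epsilon_N+\int_O|B_N|\min\Big(\frac{e^{-\eta\sigma/2}}d,\ \frac{|J|^{1/2}}{r_*^{1/2}}\Big)\dd z\le\epsilon_N+\|\one_OB_N\|_\LL.
\ee
\end{proposition}
\begin{proof}
Normalize both sizes at $z$ to one. Each of the four products in \eqref{Q} has norm $\les1+(\nu r_*)^{-1}$, which gives the second version of \eqref{bil}. If $\nu r_*\le1$, this is $\les(sr_*)^{-1/2}(Nr_*)^{-1/2}$, as needed for the first version.

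If $\nu r_*>1$, we subtract the two products in each parenthesis one factor at a time. The result is $\les|\omega_1-\omega_2|+(sr_*)^{-1/2}$. By \eqref{geometry}, $e^{-s\sigma}|\omega_1-\omega_2|\les e^{-s\sigma/2}(sr_*)^{-1/2}$. This proves \eqref{bil}.

Integrating in $s$ and using $(\sigma r_*)^{-1/2}\le2/d$, we get
\be\lb{kJpoint}
k_J\les\big(1+(Nr_*)^{-1/2}\big)\min\big(e^{-\eta\sigma/2}/d,\ (|J|/r_*)^{1/2}\big).
\ee
By \eqref{epsN}, the region $r_*\le1/N$ contributes at most $CN^{3/2}\epsilon_N\int_{r_*\le1/N}d^{-3/2}\dd z\les\epsilon_N$. This proves \eqref{kJ}.
\end{proof}

In the other direction, $W$ controls $u$.

\begin{proposition}\lb{linear}
$\displaystyle|(u-u^0)(x,y)|_s\les\epsilon_N+\sup_{|x'-x|\le1/N}\NN_{[s,\infty)}(W(x',y))$.
\end{proposition}
\begin{proof}
Call the right-hand side $M$. Since $[e^{i\phi}G_0]$ does not depend on $\kappa$, we have $W=(2r-\partial_\kappa)(-\partial_\kappa[E])$. By Lemma \ref{apriori} we can integrate this equation from $+\infty$:
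$$
[(\tau-r)E]=-\partial_\kappa[E]=\int_0^\infty e^{-2rh}W(\kappa+h)\dd h,\qquad
r[E]=\frac12\int_0^\infty(1-e^{-2rh})W(\kappa+h)\dd h.
$$
Using Cauchy--Schwarz for the last inequality, we obtain
\be\lb{Ebounds}
r\|[E]\|_s+\|[\tau E]\|_s\les M,\qquad\|[(\tau-r)E]\|_s\les M(sr)^{-1/2}.
\ee
The same bounds hold at $(x',y)$ when $|x'-x|\le1/N$.

It remains to estimate derivatives. By \eqref{alpha} and \eqref{epsN}, $|\alpha|\les N\epsilon_N$ and $|\Psi|\les N^2\epsilon_N$. For $\delta\le1/N$ we therefore have
\be\lb{interior}
|Df(x)|\les\delta^{-1}\sup_{|x'-x|\le\delta}|f(x')|+\delta\sup_{|x'-x|\le\delta}|H_{A_N}f(x')|.
\ee
Indeed, conjugate by $e^{i\phi(\cdot,x)}$ and rescale to the unit ball. The lower order coefficients become bounded, and the interior $W^{2,4}$ estimate applies. By duality, \eqref{interior} also holds for $\W(I_N)$-valued functions.

Take $\delta=\frac12\min(r,1/\nu)$. On this ball $r$ and $e^{-sr}$ change only by bounded factors. Off the diagonal, \eqref{parametrix} and $\tau S=rS$ give
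$$
(H_{A_N}+\kappa^2)E=-S,\qquad(H_{A_N}+\kappa^2)\tau E=2\kappa E-rS,
$$
$$
(H_{A_N}+\kappa^2)(\tau-r)E=2\kappa E+2\omega\cdot DE+2E/r.
$$
The first two equations, together with \eqref{Ebounds} and \eqref{interior}, yield
$$
r\|[DE]\|_s+\|[\tau DE]\|_s\les M(\nu+1/r).
$$
If $\nu r\ge1$, the right-hand side of the third equation thus has norm $\les Me^{-sr}\nu/r$. Since $(\tau-r)DE=D((\tau-r)E)+\omega E$, a last application of \eqref{interior} gives
$$
\|[(\tau-r)DE]\|_s\les M\big(\nu(sr)^{-1/2}+1/r\big).
$$
For $\nu r<1$ this is contained in the previous bound. So the contribution of $E$ to $u$ has size $\les M$. The contribution of $e^{i\phi}G_0$ is $u^0-i\kappa^{-1}e^{i\phi}(0,0,\alpha,\alpha)$, and the last term has size $\les\epsilon_N$.
\end{proof}

We now combine the two estimates and drop the assumption of compact support.

\begin{proposition}\lb{smooth}
Let $B\in\LL$ be real and divergence-free, let $A$ be given by \eqref{coulomb}, and let $G$, $u$, $u^0$ correspond to $A_N$.

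(i) If $\|B\|_\LL$ is below an absolute constant, then $|u|_s\les1$ for all $N$, $s$, $x$, $y$. If in addition $B\in\LL_0$, then $\sup_{s,x,y}|u-u^0|_s\to0$ as $N\to0$.

(ii) If $B\in\LL_0$ is of any size, then $|u|_s\les1$ for all large $N$ and all $s$, $x$, $y$. As $N\to\infty$, $|u-u^0|_s\to0$, uniformly for $s>0$, $y\in\R^3$, and $x$ in any fixed ball.

In both cases
\be\lb{second}
\|\tau^2G(x,y)\|_s\les r+N^{-1}+\int|B_N(z)|e^{-s|z-y|}\dd z.
\ee
\end{proposition}
\begin{proof}
It is enough to prove the bounds for the truncations $A^{(n)}$ of Lemma \ref{potentials}(d), uniformly in $n$. Indeed, $A_N^{(n)}=A_N$ on any fixed ball for large $n$, and $C_c^\infty$ is a core for $H_{A_N}$. So $G^{(n)}\to G$ strongly, locally uniformly in $\kappa$. On that ball the kernel $G^{(n)}-G$ solves homogeneous elliptic equations in both $x$ and $y$. It therefore tends to zero locally uniformly, together with all derivatives in $\kappa$, $x$, $y$, and the norms $\|\cdot\|_s$ converge.

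We now omit $n$. When $B\in\LL_0$, the truncated fields range over a compact subset of $\LL_0$, so the limits below are uniform in $n$.

Restrict $x$ and $y$ to an arbitrarily large ball $K_*$ that contains the $1/N$-neighborhood of $\supp B_N$. Propositions \ref{bilinear} and \ref{linear} then only involve values of $W$ on $K_*\times K_*$. By Lemma \ref{apriori} and Cauchy's estimates, $\|W\|_s$ is locally bounded in $s>0$ and is $O(s^{-2})$ at infinity, uniformly on $K_*\times K_*$. Together with \eqref{kJpoint}, this shows that
$$
M(\eta)=\sup_{x,y\in K_*}\NN_{[\eta,\infty)}(W),\qquad Y(\eta)=\sup_{x,y\in K_*}\NN_{[\eta,\infty)}(W-W^0)
$$
are finite and continuous for $\eta>0$, and tend to zero as $\eta\to\infty$. None of the constants that follow depends on $K_*$.

(i) The two propositions give
$$
M(\eta)\le C(\|B_N\|_\LL+\epsilon_N)(1+M(\eta))^2.
$$
By continuity, $M(\eta)\les\|B_N\|_\LL+\epsilon_N$ for all $\eta>0$. Now use Proposition \ref{linear} and Lemma \ref{potentials}(b, c).

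(ii) Here $o(1)$ refers to $N\to\infty$. By \eqref{kJ}, $w^0(x,y):=\NN_{(0,\infty)}(W^0)\les1$. Moreover
\be\lb{w0small}
w^0(x,y)=o(1),\quad\text{uniformly for }x\text{ in a fixed ball and }y\in\R^3.
\ee
To see this, replace the factor $B_N$ in \eqref{W0} by a nearby test field, and cut it off smoothly to the region $d\ge\delta$. The errors are small, because $\NN_{(0,\infty)}(e^{-s\sigma}|\omega_1\times\omega_2|)\les1/d$. Lemma \ref{oscillation} applies to what is left.

For a ball $K$, let $Y_K$ be defined like $Y$, with the extra restriction $x\in K$. Let $t_K$ be the supremum, over $n$ and $N\ge1$, of the $\LL$ norm of $B_N$ restricted to the unit neighborhood of $\R^3\setminus K$. Then $t_K\to0$ as $K$ increases to $\R^3$.

Suppose that $Y(\eta)\le1$. By Proposition \ref{linear}, $|u(z,y)|_s\les1$ for $s\ge\eta$, $z\in\supp B_N$, and $y\in K_*$. Write $W-W^0=Q(u-u^0,u)+Q(u^0,u-u^0)$. For $J\subset[\eta,\infty)$ we get
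\be\lb{difference}
\NN_J(W-W^0)\le o(1)+C\int|B_N(z)|\,k_J(z)\sup_{|z'-z|\le1/N,\ y'\in K_*}\NN_{[\eta,\infty)}\big((W-W^0)(z',y')\big)\dd z.
\ee
The term $o(1)$ collects the contributions of $\epsilon_N$ and $w^0(z',y')$. For these we use \eqref{w0small} inside a large ball and \eqref{kJ} outside it.

Taking $J=[\eta,\infty)$ gives $Y(\eta)\le o(1)+CY_K(\eta)+C(t_K+\epsilon_N)Y(\eta)$. Fix $K$ so large that the last term can be absorbed. Then
\be\lb{global}
Y(\eta)\le o(1)+CY_K(\eta).
\ee
Next take $x\in K$ and $J=[\eta,\eta')$ in \eqref{difference}. With \eqref{global}, this gives
\be\lb{local}
Y_K(\eta)\le Y_K(\eta')+o(1)+C_2\,\theta(J)Y_K(\eta),\qquad\theta(J)=\sup_{x\in K,\,y}\int|B_N|k_J\dd z.
\ee

In \eqref{kJ}, approximate $B_N$ by one of finitely many test fields. On their supports $r_*$ is bounded when $x\in K$, so $\sigma\ge cd^2$ there. It follows that $C_2\theta(J)\le1/2$ for all large $N$, provided that either $\inf J$ is large enough or $|J|$ is small enough. We can therefore partition $(0,\infty)$ into finitely many such intervals, independent of $N$.

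On each of these intervals, intersected with $[\eta,\infty)$, inequality \eqref{local} bounds $Y_K$ at the left endpoint by twice its value at the right endpoint, plus $o(1)$. Starting from $Y_K(\infty)=0$ and using \eqref{global}, we find that $Y(\eta)\le1$ implies $Y(\eta)=o(1)$, uniformly in $\eta$. By continuity, $\sup_{\eta>0}Y(\eta)=o(1)$. Proposition \ref{linear} and the bounds on $w^0$ now give (ii).

Finally, $\tau^2G=r^2G+e^{-\kappa r}W/(4\pi)$. So \eqref{second} follows from $|u|_s\les1$, the second version of \eqref{bil}, and $\int|B_N|/r_*\les\|B\|_\K$.
\end{proof}

\subsection{Wiener inversion and the proof of the main theorem}

Assume the hypotheses of Theorem \ref{main}. For each $N$ we choose a smooth reference potential $\tilde A$. In the small data case, $\tilde A=A_N$.

In the large data case, fix $N_1$ so small that Proposition \ref{smooth}(i) applies to the field $B_{N_1}$. This is possible by Lemma \ref{potentials}(c). With a large $N_0$ chosen below, let
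$$
\tilde A=A_N\ \text{ for }N\ge N_0,\qquad\tilde A=(A_{N_1})_N\ \text{ for }N<N_0.
$$

From now on $G$ and $u$ correspond to $\tilde A$, and $\tilde D=\nabla-i\tilde A$. Proposition \ref{smooth} applies for every $N$. The remainder $a=A-\tilde A$ is divergence-free. Since $\tilde A$ is a radial average of $A$ over distances at most $C/N$, we have, as in Lemma \ref{potentials}(b),
\be\lb{abound}
|a|\les|B|*(|x|^{-2}\one_{|x|\le C/N}).
\ee
In the sense of forms,
$$
H=H_{\tilde A}+U,\qquad U=2ia\cdot\tilde D+|a|^2+V.
$$
Let $T=UG$. For $0<s\le N$, the bound $|u|_s\les1$ gives
\be\lb{Tbound}
\|T(x,y)\|_s+r^{-1}\|\tau T(x,y)\|_s\les e^{-sr}q(x,y),\qquad q(x,y)=\frac{v(x)}r+\frac{|a(x)|}{r^2},
\ee
where $v=N|a|+|a|^2+|V|$. In particular, for $\lambda\in I_N$ the kernels $G$ and $T$ extend continuously to $s=0$.

The kernel $q$ defines an operator of norm $\les\|v\|_\K+\|a\|_{\K_2}$ on both $L^1$ and $\K$. For $\K$ this follows from
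$$
\frac1{|w-x||x-y|}\le\frac1{|w-y|}\Big(\frac1{|w-x|}+\frac1{|x-y|}\Big).
$$
In the large data case $v\in\K_0$ and $a\in\Z_0$. Approximating by test functions, we see that for fixed $N$, as $\delta\to0$,
\be\lb{tails}
q\one_{r<\delta}\to0\text{ in norm on }L^1\text{ and on }\K,\qquad q\min(1,\delta r)\to0\text{ in norm on }L^1.
\ee
At zero energy we use the operator
$$
T_0=(2iA\cdot\nabla+|A|^2+V)(-\Delta)^{-1}.
$$
It has a majorant $q$ of the same kind, with $a=A$ and $v=|A|^2+|V|$.

\begin{lemma}\lb{fredholm}
(a) Let $T$ be $T_0$ or $T(s+i\lambda)$, with $0\le s\le N$ and $\lambda\in I_N$. If $f\in L^1$ and $(I+T)f\in\K$, then $f\in\K$.

(b) The operators $I+T_0$ and $I+T(i\lambda)$, $\lambda\in I_N$, are invertible on $L^1$.
\end{lemma}
\begin{proof}
For small data both statements follow from a Neumann series. Consider large data.

(a) We have $|T|\le S_1+S_2$, where $S_1=Cq\one_{r<\delta}$ and $S_2=Cq\one_{r\ge\delta}$. For small $\delta$, $S_1$ has norm at most $1/2$ on $L^1$ and on $\K$. The operator $S_2$ maps $L^1$ into $L^1\cap\K$. By iteration,
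$$
|f|\le\sum_{j\ge0}S_1^j\big(|(I+T)f|+S_2|f|\big)\in\K.
$$

(b) Up to an error that is uniformly small in $L^1$, the functions $q(\cdot,y)$ are dominated by a single bounded function of compact support. So $T$ is weakly compact on $L^1$, and $T^2$ is compact by the Dunford--Pettis theorem. By Fredholm's alternative it suffices to prove injectivity. Let $f+Tf=0$. By (a), $f\in L^1\cap\K\subset\dot H^{-1}$.

If $T=T_0$, then $\psi=(-\Delta)^{-1}f$ is in $\dot H^1\cap L^{3,\infty}$ and solves $H\psi=0$. Hence $f=0$ by Assumption \ref{a1}.

For $T=T(i\lambda)$ we use Agmon's argument \cite{Agm}, in the spirit of \cite{GolSch}. Let $\kappa=s+i\lambda$ and $\psi_s=G(\kappa)f$. These functions are uniformly bounded and belong to $H^1$ for $s>0$. Since $|\tau G|\les1$, we also have $\|\psi_s-\psi_0\|_{L^\infty}\les s\|f\|_{L^1}$.

By dominated convergence, $U\psi_s=T(\kappa)f\to-f$ in $L^1$. The numbers $\langle U\psi_s,\psi_s\rangle$ are real, so $\langle f,\psi_0\rangle$ is real. The imaginary part of
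$$
\|\tilde D\psi_s\|_{L^2}^2+\kappa^2\|\psi_s\|_{L^2}^2=\langle f,\psi_s\rangle
$$
then reads $2s\lambda\|\psi_s\|_{L^2}^2=O(s)$. Together with the real part, this bounds $\psi_s$ in $H^1$. Thus $\psi_0\in H^1$ and $H\psi_0=\lambda^2\psi_0$. By Assumption \ref{a1}, $\psi_0=0$, so $f=(H_{\tilde A}-\lambda^2)\psi_0=0$.
\end{proof}

The next proof follows that of Wiener's theorem in \cite{BecGol}, with exponential weights added.

\begin{proposition}\lb{wiener}
There is $c_*\in(0,1]$ such that, for all $N$ and $0<s\le c_*N$, the inverse $\Omega=(I+T)^{-1}$ exists in $\U$ and
\be\lb{Omega}
\operatorname*{ess\,sup}_y\int e^{s|x-y|}\|\Omega(x,y)\|_s\dd x\les1.
\ee
\end{proposition}
\begin{proof}
For a bounded real function $\gamma$ with Lipschitz constant at most one, let $T_\gamma=e^{s\gamma}Te^{-s\gamma}$. By \eqref{Tbound}, $\|T_\gamma(x,y)\|_s\les q(x,y)$. We show that $(I+T_\gamma)^{-1}=e^{s\gamma}\Omega e^{-s\gamma}$ is bounded in $\U$, uniformly in $N$, $s$, and $\gamma$. Letting $\gamma$ increase to $|\cdot-y_0|$, for $y_0$ in a countable dense set, then gives \eqref{Omega}.

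For small data $\|T_\gamma\|_\U\le1/2$, and we are done. For large data there are three ranges of $N$.

\emph{High frequencies.} We claim that $\|T_\gamma^2\|_\U\to0$ as $N\to\infty$. By Lemma \ref{potentials}(c), the terms of $T$ that contain $a$ are negligible. By density we may assume $V\in C_c^\infty$. Then
$$
\|(VG)_\gamma^2(x,y)\|_s\le|V(x)|\,\Big\|\int e^{-\kappa\sigma}g_0(x,z)g_0(z,y)\frac{V(z)}{r_1r_2}\dd z\Big\|_s.
$$
Here $x$ and $z$ lie in a fixed ball. By Proposition \ref{smooth}(ii), each $g_0$ can be replaced by $e^{i\phi}$ at a cost of $o(1)$. The region $d\le2\delta$ contributes an amount that tends to zero with $\delta$, uniformly in $x$ and $y$. Lemma \ref{oscillation} applies to the rest, which proves the claim. We choose $N_0$ so that, for $N\ge N_0$, Proposition \ref{smooth}(ii) applies and $\|T_\gamma^2\|_\U\le1/2$. Then $(I+T_\gamma)^{-1}=(I-T_\gamma)(I-T_\gamma^2)^{-1}$.

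\emph{Low frequencies.} Let $N\to0$. By Lemma \ref{potentials}, $a\to A$ in $\Z$, $N\|a\|_\K\to0$, and $\sup|\phi|\to0$. With Proposition \ref{smooth}(i), this gives
$$
T_\gamma=e^{s(\gamma(x)-\gamma(y))-\kappa r}\,T_0(x,y)+o(1)\quad\text{in }\U.
$$
The exponential factor differs from $1$ by $O(\min(1,Nr))$ in the norm $\|\cdot\|_s$. So $T_\gamma\to T_0$ in $\U$, by \eqref{tails} applied to $T_0$. Lemma \ref{fredholm}(b) then takes care of all sufficiently small $N$.

\emph{The remaining frequencies.} Finitely many $N$ are left. Fix one of them and $\lambda_0\in I_N$, and let $I'=I_N\cap[\lambda_0-\delta,\lambda_0+\delta]$. For $\lambda\in I'$,
$$
T(s+i\lambda)-T(s+i\lambda_0)=-i(\lambda-\lambda_0)\int_0^1\tau T\big(s+i\lambda_0+i\theta(\lambda-\lambda_0)\big)\dd\theta.
$$
Contracting the variable towards $\lambda_0$ does not increase the $\W(I')$ norm. Hence \eqref{Tbound} gives, for $s\le\delta$,
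$$
\|T_\gamma(s+i\,\cdot\,;x,y)-T(i\lambda_0;x,y)\|_{\W(I')}\les\min(1,\delta r)\,q(x,y).
$$
Let $\delta$ be small. By \eqref{tails} and Lemma \ref{fredholm}(b), a Neumann series about $I+T(i\lambda_0)$ inverts $I+T_\gamma$ in the algebra defined like $\U$, with $I'$ in place of $I_N$. Cover $I_N$ by finitely many such neighborhoods and join the inverses by a smooth partition of unity. This also determines $c_*$.
\end{proof}

Let $R(\kappa)=(H+\kappa^2)^{-1}$ and $\Sigma=\{s+i\lambda\mid0<s<c_*|\lambda|/2\}$.

\begin{proposition}\lb{resolvent}
For all $N$ and $0<s\le c_*N$, and almost all $(x,y)$,
\be\lb{R1}
\|\tau R(x,y)\|_s\les e^{-sr},
\ee
\be\lb{R2}
\|\tau^2R(x,y)\|_s\les r+\Theta(x)+\Theta(y),\qquad\Theta(y)=\frac1N+\int(|B|+|V|)(z)e^{-s|z-y|}\dd z.
\ee
For $f,h\in C_c^\infty$, the function $\langle R(\kappa)f,h\rangle$ extends to a Lipschitz function on $\ov\Sigma$.
\end{proposition}
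\begin{proof}
Let $f\in C_c^\infty$. By Lemma \ref{fredholm}(a), $\Omega f\in L^1\cap\K$. So $G\Omega f\in H^1$ and $(H+\kappa^2)G\Omega f=f$, which means that $R=G\Omega$. Since $\langle\tau Rf,h\rangle=2\kappa\langle R(\kappa)f,R(\ov\kappa)h\rangle$, we get
\be\lb{tauR}
\tau R=\Omega^\dagger(\tau G)\Omega,\qquad\Omega^\dagger(x,y)=\Omega(y,x)^*.
\ee
Now \eqref{R1} follows from $\|\tau G\|_s\les e^{-sr}$ and \eqref{Omega}.

In particular, $\tau R$ is a bounded holomorphic $L^\infty(\R^6)$-valued function on $\Sigma$, and we may take its kernel to be holomorphic in $\kappa$. Also, $\langle Rf,h\rangle$ is Lipschitz on both halves of $\Sigma$. As $\kappa\to0$ in either half, we saw that $T\to T_0$ on $L^1$, while $G(\ov\kappa)h\to(-\Delta)^{-1}h$ uniformly by Proposition \ref{smooth}(i). So the two limits of $\langle Rf,h\rangle$ at $0$ agree.

We turn to \eqref{R2}. Since $s\le N$, the weight $e^{-s|z-y|}$ changes by a bounded factor over distances $C/N$. Therefore \eqref{abound} and $|x|^{-2}*|x|^{-2}=c|x|^{-1}$ give
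$$
\int\big(|\curl\tilde A|+N|a|+|a|^2\big)e^{-s|z-y|}\dd z\les(1+\|B\|_\K)\int|B|e^{-s|z-y|}\dd z.
$$
Also $\|a\|_\K\les1/N$. Thus \eqref{second} and \eqref{Tbound} imply
$$
\|\tau^2G(x,y)\|_s\les r+\Theta(y),\qquad\int\big(\|\tau T(x,y)\|_s+r\|T(x,y)\|_s\big)\dd x\les\Theta(y).
$$
We have $\tau\Omega=-\Omega(\tau T)\Omega$, $\delta_k\Omega=-\Omega(\delta_kT)\Omega$, and $\Theta(x)\le e^{sr}\Theta(y)$. With \eqref{Omega}, these give
$$
\int\Big(\|\tau\Omega(x,y)\|_s+(r+\Theta(x))\|\Omega(x,y)\|_s\Big)\dd x\les\Theta(y).
$$
Differentiating \eqref{tauR},
$$
\tau^2R=(\tau\Omega)^\dagger(\tau G)\Omega+\Omega^\dagger(\tau G)\tau\Omega+\Omega^\dagger(\tau^2G)\Omega.
$$
The first two terms are bounded by $C\Theta(x)$ and $C\Theta(y)$. In the third we use $\|\tau^2G(x',y')\|_s\les|x'-x|+r+|y-y'|+\Theta(y')$. This proves \eqref{R2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{resolvent}, the spectrum in $(0,\infty)$ is purely absolutely continuous. In view of Section \ref{spectrum}, $P_{ac}=\one_{(0,\infty)}(H)$, and this is the identity for small data.

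Fix $t\ne0$ and let $s_N=1/(|t|N)$. Let $N_*\approx|t|^{-1/2}$ be the least dyadic number with $s_{N_*}\le c_*N_*/4$. Let $\Gamma\subset\Sigma\cup\{0\}$ be the upward contour made of
\begin{itemize}
\item the vertical segments $\Gamma_N=s_N+iI_N$, for $N\ge N_*$;
\item the horizontal segments that join consecutive vertical ones;
\item the two segments between $0$ and $s_{N_*}\pm iN_*$.
\end{itemize}
Let $\zeta=\epsilon-it$, with $\epsilon>0$. Between $\Gamma$ and the imaginary axis, $|e^{\zeta\kappa^2}|\les e^{-\epsilon|\kappa|^2/2}$. For $f,h\in C_c^\infty$, Stone's formula, Cauchy's theorem, and an integration by parts give
$$
\langle e^{-\zeta H}P_{ac}f,h\rangle=\frac1{\pi i}\int_{i\R}e^{\zeta\kappa^2}\langle Rf,h\rangle\,\kappa\dd\kappa
=\frac1{2\pi i\zeta}\int_\Gamma e^{\zeta\kappa^2}\langle\tau Rf,h\rangle\dd\kappa.
$$
It suffices to show that $\int_\Gamma e^{\zeta\kappa^2}\tau R(x,y)\dd\kappa$ is $O(|t|^{-1/2})$, uniformly in $\epsilon$ and in almost all $(x,y)$.

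The parts of $\Gamma$ that are not vertical have total length $O(|t|^{-1/2})$, and the integrand is bounded on them. On $\Gamma_N$, the function $e^{\zeta\kappa^2}$ is $e^{it\lambda^2}$ times a factor bounded in $\W(I_N)$. By van der Corput's lemma, the integral of $e^{it\lambda^2-i\lambda\rho}$ over any interval is $O(|t|^{-1/2})$, uniformly in $\rho$. Hence for any function $g$
\be\lb{vdc}
\Big|\int_{\Gamma_N}e^{\zeta\kappa^2}g(\kappa)\dd\kappa\Big|\les|t|^{-1/2}\|g\|_{s_N}.
\ee

If $s_Nr\ge1$, we use \eqref{R1} in \eqref{vdc}. The sum of $e^{-s_Nr}$ over these $N$ is bounded.

If $s_Nr<1$, we integrate by parts once more, writing $e^{\zeta\kappa^2}=(2\zeta\kappa)^{-1}\partial_\kappa e^{\zeta\kappa^2}$. The boundary terms are $O(s_N)$, and $\sum_{N\ge N_*}s_N\les|t|^{-1/2}$. By \eqref{R1}, \eqref{R2}, and \eqref{vdc}, the new integral is at most
$$
C|t|^{-1/2}\Big(s_Nr+\frac{s_N}N+\int(|B|+|V|)(z)\,s_N\big(e^{-s_N|z-x|}+e^{-s_N|z-y|}\big)\dd z\Big).
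$$
The first two terms are summed as geometric series. Since $\sum_Ns_Ne^{-s_N|z-y|}\les|z-y|^{-1}$, the sum of the third is $\les\|B\|_\K+\|V\|_\K$. Letting $\epsilon\to0$ proves \eqref{decay}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In all three cases $B\in\LL_0$, by \eqref{embed}. In case (i), formula \eqref{coulomb} gives $|A|\les\langle x\rangle^{-1-\epsilon}$, where we may assume $\epsilon<1$. In case (ii), $A\in L^3$ by fractional integration and $A=O(|x|^{-2})$ at infinity, so $A\in L^2\cap L^3$. In case (iii), $A\in L^2\cap L^3$ by Sobolev's inequality. The result of \cite{KocTat} stated in Section \ref{spectrum} therefore excludes positive eigenvalues, and Theorem \ref{main} applies.
\end{proof}

\appendix
\section{Optimality of the condition on the field}

Fix $x\ne y$ and $\rho_0>r$. Let $\mu\in C_c^\infty$, $\mu\ge0$, be supported in $\{\rho<\rho_0\}$ and away from the line through $x$ and $y$. Off this line the vectors $\omega_1\pm\omega_2$ do not vanish. For large $N$ let
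$$
b=\frac{\mu\,(\omega_1+\omega_2)}{|\omega_1+\omega_2||\omega_1-\omega_2|},\qquad
A^N=\frac{\sin(N\rho^2)}{2N\rho}\,b,\qquad
w=\frac{|\omega_1+\omega_2|}{|\omega_1-\omega_2|}\Big(\frac1{r_1}+\frac1{r_2}\Big).
$$
The constants in this appendix may depend on everything except $N$. Since $\nabla\rho=\omega_1-\omega_2$,
\be\lb{AN}
\supp A^N\subset\supp\mu,\qquad\|A^N\|_{C^\alpha}=O(N^{\alpha-1}),\qquad|\nabla A^N|,\ |\curl A^N|\le\mu+O(N^{-1}).
\ee

Fix a real radial Schwartz function $f$ whose Fourier transform $\int e^{-iz\cdot\xi}f(z)\dd z$ equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. Let
$$
t=\frac1{4N},\qquad L=2N\rho_0,\qquad f_y=L^3f(L(\cdot-y)),\qquad f_x=L^3f(L(\cdot-x)).
$$

\begin{lemma}\lb{lower}
Let $A'\in C_c^\infty$ be real and vanish within distance $3\rho_0$ of $x$ and of $y$. Then, for $H=H_{A'+A^N}$,
$$
\liminf_{N\to\infty}\,(4\pi t)^{3/2}|\langle e^{-itH}f_y,f_x\rangle|\ge\frac1{8\pi}\int\mu w\dd z-\|f\|_{L^1}^2.
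$$
\end{lemma}
\begin{proof}
Let $U=H+\Delta$ and apply Duhamel's formula twice:
$$
e^{-itH}=e^{it\Delta}-i\int_0^te^{i(t-t_1)\Delta}Ue^{it_1\Delta}\dd t_1-\int_0^t\!\int_0^{t_1}e^{i(t-t_1)\Delta}Ue^{-i(t_1-t_2)H}Ue^{it_2\Delta}\dd t_2\dd t_1.
$$
The first term contributes at most $(4\pi t)^{-3/2}\|f\|_{L^1}^2$.

For $|t'|\le t$, the frequencies in $e^{it'\Delta}f_y$ travel a distance of at most $4tL=2\rho_0$. By non-stationary phase, this function and its gradient are $O(N^{-\infty})$ on $\supp A'$. By \eqref{AN} it follows that $\|Ue^{it'\Delta}f_y\|_{L^2}=O(N^{3/2})$, and likewise for $f_x$. So the double integral contributes $O(t^2N^3)=o(t^{-3/2})$. For the same reasons, in the single integral we may replace $U$ by $U_1=i(A^N\nabla+\nabla A^N)$.

Let $K_\zeta(r)=(4\pi\zeta)^{-3/2}e^{-r^2/(4\zeta)}$ be the heat kernel. Taking Laplace transforms in $\zeta>0$ shows that
$$
\int_0^\zeta K_{\zeta-\zeta'}(r_2)K_{\zeta'}(r_1)\dd\zeta'=\frac{r_1+r_2}{4\pi r_1r_2}K_\zeta(r_1+r_2).
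$$
Hence the kernel of $-\int_0^\zeta e^{(\zeta-\zeta')\Delta}U_1e^{\zeta'\Delta}\dd\zeta'$ at $(x',y')$ is
$$
-i\int A^N(z)\cdot\big(\omega_1'\partial_{r_1'}+\omega_2'\partial_{r_2'}\big)\Big(\frac{\rho'}{4\pi r_1'r_2'}K_\zeta(\rho')\Big)\dd z,
$$
where the primed quantities refer to $x'$ and $y'$. Tested on Schwartz functions, this identity continues analytically to $\zeta=it$, where the operator becomes our single integral.

Now $K_{it}(\rho')=(4\pi it)^{-3/2}e^{iN\rho'^2}$. Put $x'=x+\xi/L$ and $y'=y+\eta/L$. For fixed $\xi$ and $\eta$, uniformly on $\supp\mu$,
$$
N\rho'^2=N\rho^2+\frac\rho{\rho_0}(\omega_2\cdot\xi-\omega_1\cdot\eta)+o(1).
$$
The leading term is the one in which the derivative falls on the exponential. So the kernel, multiplied by $(4\pi it)^{3/2}$, equals
$$
\frac1{4\pi}\int\sin(N\rho^2)e^{iN\rho^2}e^{i(\rho/\rho_0)(\omega_2\cdot\xi-\omega_1\cdot\eta)}\mu w\dd z+o(1).
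$$
It is also bounded by a polynomial in $|\xi|+|\eta|$, uniformly in $N$, so dominated convergence applies. Integration against $f(\xi)f(\eta)$ replaces the second exponential by $1$, because $\rho\le\rho_0$. Finally, $\nabla\rho\ne0$ on $\supp\mu$, so $\sin(N\rho^2)e^{iN\rho^2}$ converges weakly to $i/2$ there. The limit is $\frac i{8\pi}\int\mu w$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(a) If $m\in\LL$, apply the small data part of Theorem \ref{main}.

Conversely, assume the uniform estimate and fix a line $\ell$. Let $\mu\in C_c^\infty(\R^3\setminus\ell)$ satisfy $0\le\mu<\epsilon m$ on its support. By lower semicontinuity, $\epsilon m-\mu$ is bounded below by a positive constant there. Take $x,y\in\ell$ and $\rho_0$ large enough. Then \eqref{AN} gives $|\curl A^N|\le\epsilon m$ for large $N$, and Lemma \ref{lower} with $A'=0$ yields
$$
\int\mu w\le8\pi\big(1+(4\pi)^{3/2}C\big)\|f\|_{L^1}^2.
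$$
Let $x$ and $y$ tend to opposite ends of $\ell$. Then $w\to2/\dist(\cdot,\ell)$ uniformly on $\supp\mu$. Taking the supremum over $\mu$ and then over $\ell$ shows that $m\in\LL$.

(b) Fix $\epsilon>0$ and disjoint balls $O_j$ inside the unit ball. We construct $A_j\in C_c^\infty(O_j)$ inductively. Choose $x\ne y$ near the center of $O_j$, and $\rho_0=2|x-y|$, so that the balls of radius $3\rho_0$ about $x$ and $y$ lie in $O_j$.

Near the midpoint of $[x,y]$ we have $w\approx1/d$, which is not square integrable. So we can choose $\mu$ with $\|\mu\|_{L^2}\le\epsilon2^{-j-1}$ and with $\int\mu w$ as large as we like. Apply Lemma \ref{lower} with $A'=A_1+\dots+A_{j-1}$, and let $A_j=A^N$ with $N$ large. We obtain $t_j>0$ and Schwartz functions $f_j$, $h_j$ of unit $L^1$ norm such that
\be\lb{bad}
t_j^{3/2}|\langle e^{-it_jH_A}f_j,h_j\rangle|>j
\ee
for $A=A_1+\dots+A_j$. By \eqref{AN} we can also arrange that $\|A_j\|_{H^1}+\|A_j\|_{C^{1-1/j}}\le\epsilon2^{-j}$.

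The resolvent of $H_A$ depends continuously on $A\in L^\infty$. So \eqref{bad} persists under perturbations of $A$ whose $L^\infty$ norm is at most some $\delta_j>0$. At step $j$ we take $N$ large enough that, in addition, $\|A_j\|_{L^\infty}\le2^{-j}\min_{i<j}\delta_i$. Then $A=\sum_jA_j$ has the stated regularity and satisfies \eqref{bad} for every $j$.

It remains to check the spectral properties of $H_A\ge0$. By Section \ref{spectrum}, it has no eigenvalues and no resonance at zero. Since $A$ is bounded and compactly supported, there is no singular continuous spectrum, by the Agmon--Kato--Kuroda theorem in \cite{IonSch}. Hence $P_{ac}=I$, and \eqref{decay} fails.
\end{proof}

\end{document}
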